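\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}

\numberwithin{equation}{section}

\title[Classifying compact complex manifolds]{On the complexity of classifying compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that biholomorphism of compact complex manifolds is an essentially countable Borel equivalence relation which is not universal. In each dimension greater than one, it is incomparable with the universal treeable relation. Thus compact complex manifolds are strictly easier to classify than open Riemann surfaces. The obstruction is general: the Bernoulli shift of a non-amenable group has no non-trivial homomorphism to a relation generated by countably many diffeomorphisms of a finite-dimensional manifold.
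\end{abstract}

\maketitle

\section{Introduction.}
\label{intro}

Let $M$ be a closed connected $C^\infty$ manifold and let $\I(M)$ be the set of its integrable almost complex structures. This is a Polish space for the $C^\infty$ topology. There are only countably many such $M$ up to diffeomorphism, so the disjoint union
\begin{equation}
\I:=\bigsqcup_M \I(M)
\end{equation}
is Polish too. Each $J\in\I$ defines a connected compact complex manifold $X_J$, and all of them occur. We write $J\cong J'$ when $X_J$ and $X_{J'}$ are biholomorphic, and $\cong_n$ for the restriction of this relation to complex dimension $n$.

Given equivalence relations $E$ and $E'$ on standard Borel spaces, one says that $E$ is \emph{Borel reducible} to $E'$, and writes $E\leq_B E'$, if there is a Borel map $f$ with
\begin{equation}
x\,E\,y\iff f(x)\,E'\,f(y).
\end{equation}
This means that the classes of $E'$ can serve as complete invariants for $E$. A Borel relation is \emph{countable} if its classes are, and \emph{essentially countable} if it reduces to a countable Borel relation. A countable Borel relation is \emph{treeable} if its classes are the components of a Borel graph without cycles.

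Let $E_\infty$ be the orbit relation of the shift of the free group $F_2$ on $\{0,1\}^{F_2}$, and let $E_{\infty T}$ be its restriction to the free part. Every countable Borel relation reduces to $E_\infty$, and every treeable one reduces to $E_{\infty T}$. They are called the \emph{universal} and the \emph{universal treeable} relation. Together with equality of real numbers and eventual equality $E_0$ of binary sequences, they form the usual scale \cite{DJK}, \cite{JKL}
\begin{equation}
\label{scale}
(=_\R)\ <_B\ E_0\ <_B\ E_{\infty T}\ <_B\ E_\infty .
\end{equation}
In this note we locate compact complex manifolds with respect to this scale. We prove that
\begin{equation}
\label{result1}
(\cong)\ <_B\ E_\infty
\end{equation}
and that
\begin{equation}
\label{result2}
E_{\infty T}\not\leq_B(\cong),\qquad (\cong_n)\not\leq_B E_{\infty T}\quad\text{for all } n\geq 2 .
\end{equation}
There is no K\"ahler assumption and no bound on the dimension or on the number of moduli. Section \ref{motive} explains where the question comes from and reviews earlier work.

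The proof has two parts. In the first one, we cut down the Kuranishi spaces until each biholomorphism class has only countably many representatives. What is left is a subset of a countable union of Euclidean spaces, on which the identifications are made by countably many local holomorphic maps. We know nothing else about these maps, and the second part shows that nothing else is needed. Suppose that a Bernoulli shift of a non-amenable group is sent to $\R^d$ in such a way that the group moves points by Lipschitz maps. Knowing the image of a point to a given precision, one knows the images of its translates to about the same precision. But non-amenability forces finitely many translates of an observable to carry much more entropy than the observable itself. These two facts are compatible only if almost everything is sent into a single class.

\section{Motivations}
\label{motive}

Compact Riemann surfaces are classified by the points of their moduli spaces, so $\cong_1$ lies at the bottom of \eqref{scale}. In higher dimension, Kuranishi's theorem \cite{Kur} still says that complex structures depend locally on finitely many parameters. However, the set of parameters which give the same manifold can be wild. It is well known that it can be dense for tori of dimension two, and Verbitsky \cite{Ver} has shown that the mapping class group acts ergodically in the case of tori and of hyperk\"ahler manifolds. In general one has a moduli stack, described by a holonomy groupoid over the Kuranishi spaces \cite{Mee}, and no Hausdorff moduli space.

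Borel reducibility measures how far such a quotient is from being a space. It was applied to complex geometry by Hjorth and Kechris \cite{HK}. They proved that conformal equivalence of arbitrary Riemann surfaces is bireducible with $E_\infty$, and that complex manifolds of dimension at least two cannot be classified by countable structures. We refer to \cite{BS} for a recent account and for other classes of manifolds. The lower bounds of \cite{HK} use non-compact manifolds with infinitely many moduli. They leave the classical case undecided.

\medskip
\noindent{\bf Classification Problem.} {\sl Where does biholomorphism of compact complex manifolds stand with respect to \eqref{scale}? In particular, is it universal?}
\medskip

To our knowledge, this has not been answered before. The known ways of bounding a relation from above require some information on a group which generates it. Adams and Kechris \cite{AK} use Zimmer's superrigidity to compare actions of linear groups. Thomas \cite{Tho} uses Popa's superrigidity to show that a relation which reduces to a free action of a countable group is never universal. Hjorth \cite{Hjo} shows that $E_{\infty T}$ does not reduce to a modular action, that is one preserving a separating sequence of countable partitions; see \cite{ET} for extensions. Actions on homogeneous spaces with their Haar measure can often be told apart from Bernoulli shifts by Popa's notion of rigidity \cite{IS}.

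For general compact complex manifolds, no such group is available, and the holonomy maps need not be isometric or algebraic. Besides, a Borel reduction may carry the Bernoulli measure to a very singular one. So we need an obstruction which uses only the finiteness of the dimension. This is Theorem \ref{holder}.

Its proof combines two ingredients. The first is the entropy inequality for factors of Bernoulli shifts of Cs\'oka, Harangi and Vir\'ag \cite{CHV}. The second is a count of cubes which goes back to Kushnirenko's bound on the entropy of a diffeomorphism \cite{Kus}; compare Burton \cite{Bur} for non-amenable groups. These counts concern a given action. Here the map which relates a point to its translate is allowed to depend measurably on the point, with no integrability condition.

\section{The transversals $Y_d$.}
\label{transversals}

All complex spaces below are reduced and have countable topology. The components of a complex manifold may have different dimensions. By a \emph{piece} of a complex manifold, we mean a locally closed complex submanifold biholomorphic to a connected open subset of some $\C^d$, $d\geq 0$.

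\begin{lemma}
\label{rank}
Let $u$ be a holomorphic map from a complex space $Z$ to a complex manifold. Then $Z$ is a countable union of connected locally closed submanifolds $Z'$ such that $u|_{Z'}$ has constant rank and $u(Z')$ is a piece whose dimension is that rank.
\end{lemma}

\begin{proof}
Covering $Z$ by countably many open sets, we may assume that it has finite dimension, and argue by induction on this dimension. The singular locus of $Z$ has smaller dimension. So has the analytic subset of the regular part on which the rank of $u$ is not locally maximal. On what remains, apply the constant rank theorem near each point and extract a countable subcover.
\end{proof}

In particular, a locally closed analytic subset of a manifold is a countable union of pieces.

We use Kuranishi's theorem in the following form, see \cite{Kur} and also \cite{Mee}. Given $J_0\in\I(M)$, there are an analytic subset $K$ of a ball, a holomorphic family $(X_s)_{s\in K}$ of compact complex manifolds, a neighborhood $U$ of $J_0$ and a continuous map $\Xi:U\to K$ such that $X_J$ is biholomorphic to $X_{\Xi(J)}$ for all $J\in U$.

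Countably many such $U$ cover $\I$. Let $B$ be the disjoint union of the corresponding balls, $S\subset B$ the union of the sets $K$, and $\mathcal X\to S$ the union of the families. Using for each $J$ the first $U$ which contains it, we obtain a Borel reduction
\begin{equation}
\label{kappa}
\kappa:\I\longrightarrow S
\end{equation}
of $\cong$ to the relation
\begin{equation}
R:=\{(s,t)\in S\times S\mid X_s\text{ is biholomorphic to }X_t\}.
\end{equation}

\begin{lemma}
\label{Rpieces}
The set $R$ is a countable union of pieces of $B\times B$.
\end{lemma}

\begin{proof}
The compact subspaces of the fibers of $\mathcal X\times\mathcal X\to S\times S$ are parametrized by a complex space over $S\times S$, the relative Douady space \cite{Pou}. It has countable topology by a theorem of Fujiki \cite{Fuj}. The graphs of biholomorphisms $X_s\to X_t$ form an open subset of it, whose image in $S\times S$ is $R$. Apply Lemma \ref{rank}.
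\end{proof}

Hence $R$ is $\sigma$-compact, and $\cong$ is Borel.

The classes of $R$ may have positive dimension. To cut them down, we fix a countable collection $\T$ of pieces of $B$, with union $S$, which has the following two properties. Here $p$ is the first projection of $B\times B$.
\begin{enumerate}[(a)]
\item Let $Q\in\T$, let $z$ be a coordinate of the ambient ball which is not constant on $Q$, and let $c\in\mathbb Q+i\mathbb Q$. Then $Q\cap\{z=c\}$ is a union of members of $\T$.
\item Let $P,Q\in\T$. Then $R\cap(P\times Q)$ is a countable union of connected locally closed submanifolds $Z$ such that $p|_Z$ has constant rank and $p(Z)$ is a member of $\T$ whose dimension is that rank.
\end{enumerate}
Such a collection exists. Start with a countable cover of $S$ by pieces contained in $S$. By Lemmas \ref{rank} and \ref{Rpieces}, we can satisfy (a) and (b) for its members by adding countably many pieces contained in $S$. Repeat this for the enlarged collection, and take the union over all steps.

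For $s\in S$, let $e(s)$ be the smallest dimension of a member of $\T$ which meets the $R$-class of $s$. This function is constant on classes. It is Borel, because $\{e\leq d\}$ is the union of the $\sigma$-compact sets $p(R\cap(B\times P))$ for $P\in\T$ of dimension at most $d$.

\begin{definition}
Let $P_{d,0},P_{d,1},\dots$ be the members of $\T$ of dimension $d$, each of them identified with an open subset of $\C^d$. We set
\begin{equation}
Y_d:=\{(s,j)\mid s\in P_{d,j},\ e(s)=d\}\ \subset\ \C^d\times\N\ \subset\ \R^{2d+1}
\end{equation}
and denote by $R_d$ the Borel equivalence relation induced by $R$ on $Y_d$.
\end{definition}

\begin{proposition}
\label{etale}
Each $R_d$ is contained in a countable union of graphs of Lipschitz maps between subsets of $\R^{2d+1}$. Moreover, $\cong$ is Borel reducible to the disjoint union of the $R_d$.
\end{proposition}

\begin{proof}
Let $P,Q\in\T$ have dimension $d$ and let $(s,t)\in R\cap(P\times Q)$ with $e(s)=d$. Let $Z$ be one of the manifolds of (b) containing $(s,t)$.

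Assume that the fibers of $p|_Z$ have positive dimension. Then the class of $s$ contains a connected submanifold of $Q$ of positive dimension. Some coordinate $z$ is not constant on it, so has open image and takes a value $c\in\mathbb Q+i\mathbb Q$. The analytic set $Q\cap\{z=c\}$ has dimension less than $d$. By (a), we get $e(s)<d$, a contradiction.

So $p|_Z$ is an immersion. Since $s$ belongs to $p(Z)\in\T$, its rank is at least $e(s)=d$. Therefore $p:Z\to P$ is a local biholomorphism. It follows that $Z$ is a countable union of graphs of holomorphic maps from open subsets of $P$ to $Q$, hence a countable union of Lipschitz graphs. There are countably many triples $(P,Q,Z)$, and the first assertion is proved.

In particular, the classes of $R_d$ are countable. By definition of $e$, every $R$-class is represented in $Y:=\bigsqcup_d Y_d$. Thus the Borel set
\[
\{(s,(t,j))\in S\times Y\mid (s,t)\in R\}
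\]
has non-empty countable fibers over $S$. By the Lusin--Novikov theorem \cite[18.10]{Kec}, it contains the graph of a Borel map $\rho:S\to Y$. Then $\rho\circ\kappa$ is the desired reduction.
\end{proof}

\section{Bernoulli shifts and the complexity of biholomorphism.}
\label{bernoulli}

Let $\Gamma$ be a countable group. A \emph{Bernoulli shift} of $\Gamma$ is a product $(\Omega,\mu)=(\Omega_0,\mu_0)^\Gamma$ of copies of a standard probability space, with the action
\begin{equation}
(\gamma\omega)_v=\omega_{\gamma^{-1}v}.
\end{equation}
It is ergodic when $\Gamma$ is infinite. We call it non-trivial if $\mu_0$ is not a Dirac mass. Here is the answer to the Classification Problem.

\begin{theorem}
\label{main}
Biholomorphism of compact complex manifolds has the following properties.
\begin{enumerate}[\rm (i)]
\item The relation $\cong$ is Borel and essentially countable.
\item Let $(\Omega,\mu)$ be a Bernoulli shift of a countable non-amenable group $\Gamma$. Let $J:\Omega\to\I$ be a measurable map such that $J(\gamma\omega)\cong J(\omega)$ for all $\gamma$ and almost all $\omega$. Then almost all the manifolds $X_{J(\omega)}$ are biholomorphic to a single one.
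\item For $n\geq 2$, the relation $\cong_n$ is not Borel reducible to a treeable countable Borel relation.
\end{enumerate}
\end{theorem}

The main point is (ii). It comes from a statement in which complex structures play no role.

\begin{theorem}
\label{holder}
Let $0<\alpha\leq 1$. Let $E$ be an equivalence relation on a Borel set $Y\subset\R^d$. Assume that $E$ is contained in a countable union of graphs of $\alpha$-H\"older maps between subsets of $\R^d$. Let $(\Omega,\mu)$ be a Bernoulli shift of a countable non-amenable group $\Gamma$, and let $f:\Omega\to Y$ be a measurable map with
\begin{equation}
\label{hom}
f(\omega)\,E\,f(\gamma\omega)\qquad\text{for all }\gamma\in\Gamma\text{ and almost all }\omega .
\end{equation}
Then $f$ sends a set of full measure into a single $E$-class.
\end{theorem}

The orbits of a non-trivial Bernoulli shift of an infinite group have measure zero, and the free part of $\{0,1\}^{F_2}$ has full measure for the uniform product measure. So a map which sends almost everything into one class is not a reduction of $E_{\infty T}$. With the theorem of Hjorth and Kechris recalled in Section \ref{motive}, this gives

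\begin{corollary}
\label{cor1}
The relations \eqref{result1} and \eqref{result2} hold. Biholomorphism of compact complex manifolds is Borel reducible to conformal equivalence of Riemann surfaces, and there is no reduction in the other direction.
\end{corollary}

Embedding a manifold in a Euclidean space and taking $\alpha=1$, we also obtain

\begin{corollary}
\label{cor2}
Let $E$ be generated by countably many $C^1$-diffeomorphisms between open subsets of a second countable manifold of finite dimension. Then $E_{\infty T}\not\leq_B E$. For no invariant probability measure is $E$ orbit equivalent to a non-trivial Bernoulli shift of a non-amenable group.
\end{corollary}

For example, the treeable relation defined by the free part of the action of $\text{SL}_2(\Z)$ on $\R^2/\Z^2$ is not universal treeable.

We first prove Theorem \ref{holder}, in five lemmas, keeping its notation throughout. Logarithms are in base two and $H$ is Shannon entropy. An \emph{observable} is a measurable map $q$ from $\Omega$ to a finite set. For a finite set $F\subset\Gamma$, we write $q_F:=(q\circ\gamma)_{\gamma\in F}$.

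The first lemma is a form of the inequality of \cite{CHV}. We include the argument, which is theirs, to have the exact statement that we need.

\begin{lemma}
\label{entropy}
For every $\beta>0$, there is a non-empty finite set $F\subset\Gamma$ such that every observable $q$ satisfies
\begin{equation}
H(q_F)\geq\beta H(q).
\end{equation}
\end{lemma}

\begin{proof}
By F\o lner's criterion, there are a finite set $F_0$ and $\epsilon>0$ such that $|F_0A|\geq(1+\epsilon)|A|$ for all finite $A\subset\Gamma$. Taking a power of $F_0$, we find $F$ with
\begin{equation}
\label{folner}
|F^{-1}A|\geq\beta|A|\qquad\text{for all finite }A\subset\Gamma .
\end{equation}
For a fixed set of values, $H(q)$ and $H(q_F)$ are continuous under convergence in measure of $q$. So we may assume that $q$ depends on finitely many coordinates, through a finite partition of $\Omega_0$. We may then assume that $\Omega_0$ is finite.

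Let $u$ be an observable depending on finitely many coordinates and let $v\in\Gamma$. Choose a finite set $W\subset\Gamma$ containing $v$ and the indices of these coordinates. Let $\varphi_u(v)\geq 0$ be the average, over all linear orders $\prec$ on $W$, of the conditional mutual information
\begin{equation}
\label{mutual}
H(u\mid\omega_{\prec v})-H(u\mid\omega_{\prec v},\omega_v)
=H(\omega_v\mid\omega_{\prec v})-H(\omega_v\mid\omega_{\prec v},u),
\end{equation}
where $\omega_{\prec v}=(\omega_w)_{w\prec v}$. The coordinates are independent, and a uniform random order restricts to a uniform random order. Hence $\varphi_u(v)$ does not depend on $W$, and it vanishes if $u$ does not depend on $\omega_v$.

Summing the left-hand side of \eqref{mutual} over $v\in W$ gives $\sum_v\varphi_u(v)=H(u)$. The right-hand side shows that $\varphi_u\leq\varphi_{u'}$ when $u$ is a function of $u'$. Finally $\varphi_{q\circ\gamma}(v)=\varphi_q(\gamma v)$, since $(\gamma\omega)_{\gamma v}=\omega_v$. Using \eqref{folner}, we get
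\begin{align*}
H(q_F)\geq\sum_v\max_{\gamma\in F}\varphi_q(\gamma v)
&=\int_0^\infty\bigl|F^{-1}\{\varphi_q>t\}\bigr|\,dt\\
&\geq\beta\int_0^\infty\bigl|\{\varphi_q>t\}\bigr|\,dt=\beta H(q).\qedhere
\end{align*}
\end{proof}

The next statement is the well known expansion property of these shifts. It follows from the previous one.

\begin{lemma}
\label{expansion}
For every $0<\delta<1/2$, there is a finite set $F'\subset\Gamma$ such that $\mu(F'A)\geq1-\delta$ whenever $\mu(A)\geq1/2$.
\end{lemma}

\begin{proof}
Let $F$ be given by Lemma \ref{entropy} for $\beta=2$. Assume that $1/2\leq\mu(A)\leq1-\delta$ and let $q=\mathbf 1_A$. Then
\[
2H(q)\leq H(q_F)\leq H(q)+\sum_{\gamma\in F}H(\mathbf 1_{A\triangle\gamma^{-1}A}),
\]
and $H(q)$ is bounded below by a positive number depending only on $\delta$. So there is $c>0$, independent of $A$, such that $\mu(\gamma^{-1}A\setminus A)\geq c$ for some $\gamma\in F$. Take $F'=(F^{-1}\cup\{1\})^k$ with $k\geq1/c$.
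\end{proof}

For an integer $s\geq 0$, we call \emph{$s$-cell} the preimage by $f$ of a half-open dyadic cube of side $2^{-s}$. The $s$-cells form a countable partition of $\Omega$, which gets finer as $s$ grows. Let $N_s$ be the smallest number of $s$-cells whose union has measure at least $1/2$, and set
\begin{equation}
h_s:=\log N_s .
\end{equation}
This sequence is non-decreasing. Since half of the law of $f$ is carried by a bounded set, we have
\begin{equation}
\label{linear}
h_s\leq ds+O(1).
\end{equation}
Fix an integer $\ell\geq1/\alpha$.

\begin{lemma}
\label{cells}
Let $F\subset\Gamma$ be finite and let $\delta>0$. There are a set $G\subset\Omega$ with $\mu(G)\geq1-\delta$ and an integer $C$ with the following property. For every $s$, every $\ell s$-cell $D$ and every $\gamma\in F$, the set $\gamma(D\cap G)$ meets at most $C$ of the $s$-cells.
\end{lemma}

\begin{proof}
Let $g_1,g_2,\dots$ be $\alpha$-H\"older maps whose graphs cover $E$. Extending them by continuity, we may assume that the graphs are closed. Let $G$ be the set of $\omega$ such that, for each $\gamma\in F$, we have $f(\gamma\omega)=g_j(f(\omega))$ for some $j\leq m$. It is measurable, and by \eqref{hom} its measure is at least $1-\delta$ for $m$ large.

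Let $L$ be a common H\"older constant of $g_1,\dots,g_m$. Each of these maps sends the part of its domain lying in a cube of side $2^{-\ell s}$ to a set of diameter at most $Ld^{\alpha/2}2^{-s}$. Such a set meets at most $C_0$ dyadic cubes of side $2^{-s}$, with $C_0$ independent of $s$. Take $C=mC_0$.
\end{proof}

\begin{lemma}
\label{bulk}
For every $0<\delta<1/2$, there is an integer $C'$ such that, for every $s$, some union of at most $C'N_{\ell s}$ of the $s$-cells has measure at least $1-\delta$.
\end{lemma}

\begin{proof}
Let $F'$ be given by Lemma \ref{expansion} for $\delta/2$. Let $G$ and $C$ be given by Lemma \ref{cells} for $F'$ and $\delta/(2|F'|)$. Let $A$ be a union of $N_{\ell s}$ of the $\ell s$-cells with $\mu(A)\geq1/2$. Then
\[
\mu\bigl(F'(A\cap G)\bigr)\geq\mu(F'A)-|F'|\,\mu(\Omega\setminus G)\geq1-\delta,
\]
and $F'(A\cap G)$ meets at most $|F'|CN_{\ell s}$ of the $s$-cells.
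\end{proof}

\begin{lemma}
\label{growth}
There is a constant $c$ such that, for every $s$,
\begin{equation}
\label{toofast}
h_{\ell^2s}\geq3\ell^2h_s-c .
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be given by Lemma \ref{entropy} for $\beta=24\ell^2$ and put $\delta=1/(4|F|)$. Let $G$, $C$ and $C'$ be given by Lemmas \ref{cells} and \ref{bulk} for these data. None of them depends on $s$.

Number the $s$-cells of positive measure $D_1,D_2,\dots$ by non-increasing measure, and put $m=C'N_{\ell s}$. Let $q$ be the observable equal to $i$ on $D_i$ for $i\leq m$, and to $0$ elsewhere. By Lemma \ref{bulk}, the set $\{q=0\}$ has measure at most $\delta\leq 1/4$. The cells $D_i$ with $i<N_s$ have total measure less than $1/2$. So those with $N_s\leq i\leq m$ have total measure at least $1/4$. Each of the latter has measure at most $1/i\leq1/N_s$. Hence $H(q)\geq h_s/4$ and
\begin{equation}
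\label{lower}
H(q_F)\geq6\ell^2h_s .
\end{equation}

On the other hand, Lemma \ref{bulk} applied to $\ell s$ gives a union of at most $C'N_{\ell^2s}$ of the $\ell s$-cells of measure at least $1-\delta$. Let $G'$ be its intersection with $G$, so that $\mu(G')\geq1-2\delta$. By Lemma \ref{cells}, the observable $q_F$ takes at most $C^{|F|}C'N_{\ell^2s}$ values on $G'$. It takes at most $(m+1)^{|F|}$ values on the whole of $\Omega$. Conditioning on $\mathbf 1_{G'}$, we find
\[
H(q_F)\leq1+\log\bigl(C^{|F|}C'N_{\ell^2s}\bigr)+2\delta|F|\log(m+1).
\]
As $2\delta|F|\leq1$ and $N_{\ell s}\leq N_{\ell^2s}$, this yields
\begin{equation}
\label{upper}
H(q_F)\leq2h_{\ell^2s}+O(1)
\end{equation}
uniformly in $s$. Compare \eqref{lower} and \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Assume that the law of $f$ has no atom. The sum of the squares of the measures of the $s$-cells decreases to
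\[
(\mu\times\mu)\{(\omega,\omega')\mid f(\omega)=f(\omega')\}=0 .
\]
So the largest measure of an $s$-cell tends to zero, and $h_s$ tends to infinity. By \eqref{toofast}, there is $s_0$ such that $h_{\ell^2s}\geq2\ell^2h_s>0$ for all $s\geq s_0$. Iterating, we get
\[
h_{\ell^{2k}s_0}\geq2^k\ell^{2k}h_{s_0}\qquad\text{for all }k,
\]
which contradicts \eqref{linear}.

Hence the law of $f$ has an atom $y$. The class of $y$ is countable, because $E$ is covered by countably many graphs. Its preimage by $f$ is measurable, has positive measure, and is invariant up to a null set by \eqref{hom}. By ergodicity it has full measure.
\end{proof}

For point (iii) of Theorem \ref{main}, tori are enough. The next lemma is a direct application of known results on $\ell^2$-Betti numbers.

\begin{lemma}
\label{tori}
For $n\geq2$, some non-treeable countable Borel relation is Borel reducible to $\cong_n$.
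\end{lemma}

\begin{proof}
Let $\mathcal L=\text{SL}_4(\R)/\text{SL}_4(\Z)$ be the space of lattices of covolume one in $\C^2$, with its invariant probability measure. Two such lattices define biholomorphic tori if and only if they lie in the same orbit of
\[
\mathcal G:=\{g\in\text{GL}_2(\C)\mid|\det g|=1\}/\{\pm1\}.
\]
Choose a basis of $\Lambda\in\mathcal L$ in a Borel way. Then $\Lambda\mapsto(\C^2/\Lambda)\times\mathbb P^{n-2}$ defines a Borel map to $\I$. It reduces the orbit relation of $\mathcal G$ to $\cong_n$, since the first factor is the Albanese torus of the product.

The action of $\mathcal G$ is ergodic by Moore's theorem. It is also essentially free. Indeed, if $h\Z^4$ has a non-trivial stabilizer, then $hAh^{-1}$ is $\C$-linear for some non-scalar $A\in\text{SL}_4(\Z)$. For fixed $A$ this is a proper algebraic condition on $h$, because the conjugates of multiplication by $i$ span $\mathfrak{sl}_4(\R)$.

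The group $\mathcal G$ is unimodular and non-amenable. It contains as a lattice the fundamental group of a closed hyperbolic $3$-manifold, whose first $\ell^2$-Betti number is zero \cite{Dod}. By \cite{KPV}, the orbit relation of an essentially free ergodic probability preserving action of such a group induces on a Borel cross section a countable probability preserving relation. This relation is ergodic and non-amenable, and its $\ell^2$-Betti numbers are proportional to those of the lattice. But a treeable relation with vanishing first $\ell^2$-Betti number is amenable \cite{Gab}. So the cross section relation is not treeable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Point (i) is given by Lemma \ref{Rpieces} and Proposition \ref{etale}. For (ii), compose $J$ with the reduction of Proposition \ref{etale}. The index $d$ such that the image of $\omega$ lies in $Y_d$ is an invariant function, hence is constant almost everywhere. Now apply Theorem \ref{holder} to $R_d$, with $\alpha=1$. Finally, a countable Borel relation which reduces to a treeable one is treeable \cite[\S 3]{JKL}, so (iii) follows from Lemma \ref{tori}.
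\end{proof}

\section{Final Comments.}
\label{final}

In Theorem \ref{holder}, the H\"older constants are arbitrary, but the exponent must be the same for all the maps. To see this, list the elements $v_1,v_2,\dots$ of $F_2$ by non-decreasing length and embed $\{0,1\}^{F_2}$ in $\R$ by $\omega\mapsto\sum_j\omega_{v_j}3^{-j}$. The ball of radius $r$ in $F_2$ has $2\cdot3^r-1$ elements. It follows that an element of length $k$ acts on the image by a H\"older map of exponent $3^{-k-1}$. Thus $E_\infty$ itself is a countable union of H\"older graphs on the line.

Points (i) and (ii) of Theorem \ref{main} also hold for bimeromorphic equivalence. By resolution of singularities, $X_s$ and $X_t$ are bimeromorphic if and only if some $X_u$ of the same dimension has holomorphic maps of degree one to both. The graphs of maps of degree one form an open subset of the relative Douady space. Taking the fiber product of two copies of this subset over $u$, we see that Lemma \ref{Rpieces} remains true. The rest of the proof is unchanged.

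Several questions remain. We do not know whether $\cong$ reduces to a free action of a countable group. We do not know either whether the chain
\[
(\cong_2)\ \leq_B\ (\cong_3)\ \leq_B\ (\cong_4)\ \leq_B\ \cdots
\]
is strictly increasing. Since the number of moduli is already unbounded for surfaces, counting parameters does not decide this. It would require some control of the holonomy maps in terms of the dimension of the manifolds themselves.

\end{document}
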